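\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Boundary estimates with measurable coefficients]{Sharp boundary estimates for fractional Laplacian type equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the boundary behavior of solutions to fractional Laplacian type equations whose kernel coefficient is merely measurable. To each coefficient and each direction we attach a doubling measure on $\R^n$. In every $C^{1,\alpha}$ domain, the square of $u/d^s$ for the torsion function $u$ is comparable to the density, at scale $d$, of the measure attached to the normal. The same measures give sharp two-sided Green function estimates. It follows, with no regularity of the coefficient, that the Calder\'on--Zygmund estimates for $u/d^s$ and the Hopf lemma hold in quadratic mean over translations, and that solutions are $C^s$ at almost every boundary point of almost every translate of the domain. The quadratic mean cannot be replaced by any other. The method also shows that, for every symmetric second order elliptic operator in divergence form, elliptic measure and surface measure are mutually absolutely continuous on almost every vertical translate of a Lipschitz graph.
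\end{abstract}

\maketitle

\section{Introduction}
We study the Dirichlet problem
\begin{equation}\label{eq.main}
\left\{\begin{alignedat}{2}
\cL_Au&=f&&\qquad\text{in }\Omega,\\
u&=0&&\qquad\text{in }\R^n\setminus\Omega,
\end{alignedat}\right.
\qquad\quad
\cL_Au(x)=\mathrm{P.V.}\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}A(x,y)\,dy.
\end{equation}
Here $n\ge2$, $s\in(0,1)$, $\Omega$ is a bounded $C^{1,\alpha}$ domain with $\alpha\in(0,1]$, and $A$ is a Borel function such that
\begin{equation}\label{cond.A}
A(x,y)=A(y,x),\qquad \Lambda^{-1}\le A(x,y)\le\Lambda .
\end{equation}
Let $d(x)=\dist(x,\partial\Omega)$. We ask how $u$ compares with $d^s$ when nothing beyond \eqref{cond.A} is assumed.

The second order model is $-\mathrm{div}(M(x)Du)=f$, and its boundary theory is graded by the regularity of $M$. A small BMO norm gives global Calder\'on--Zygmund estimates \cite{BW04}. Smooth periodic coefficients give Lipschitz bounds that are uniform in the period \cite{AL87}. For general $M$, even a continuous one, elliptic measure can be singular with respect to surface measure on a smooth boundary \cite{CFK81,MM80}. The extensions of Dahlberg's theorem \cite{Dah77} therefore restrict how $M$ varies across the boundary, for instance by independence of the transversal variable \cite{JK81}, periodicity \cite{KS11} or a Carleson condition \cite{KP01}.

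For the fractional Laplacian in a smooth domain, the Green function is comparable to
\begin{equation}\label{eq.classical}
\mathbf G(x,y)=|x-y|^{2s-n}\left(\frac{d(x)}{d(x)+|x-y|}\right)^s\left(\frac{d(y)}{d(y)+|x-y|}\right)^s,
\end{equation}
see \cite{CS98,Kul97}, and $u/d^s$ is regular up to the boundary \cite{RS14,Gru15}. Ros-Oton and Weidner \cite{RW24} proved $C^s$ regularity for all translation invariant coefficients. Grube and Ros-Oton \cite{GR26} reached general translation invariant operators of order $2s$. Kim and Weidner \cite{KW24} obtained $C^s$ regularity and two-sided bounds by \eqref{eq.classical} for H\"older continuous coefficients. Our starting point is the work of Byun, Kim and Kumar \cite{BKK24}. They proved that $f\in L^q$ implies $u/d^s\in L^{nq/(n-sq)}$ if $A$ is VMO, and that $f\in L^{n/s,1}$ implies $u/d^s\in L^\infty$ if $A$ is Dini continuous. For rougher domains see \cite{BKS25} and the fractional Dahlberg theorem of \cite{CFR26}. For the fractional $p$-Laplacian see \cite{IM26} and its references.

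These results rest on the kernel being close to a translation invariant one at small scales. Without such an assumption the exponent $s$ can change, as the model in Appendix \ref{app} shows. What is known under \eqref{cond.A} alone is H\"older decay with an unspecified exponent \cite{KKP16,KLW26} and the boundary Harnack principle \cite{CC24}. The latter compares solutions with one another, but not with $d^s$.

We show that the exponent $s$ still governs every coefficient satisfying \eqref{cond.A}:
\begin{enumerate}
\item The square of $u/d^s$ is the density at scale $d$ of a measure on $\R^n$. This measure depends on $A$ and on the normal direction, but not otherwise on $\Omega$.
\item The $L^q$ and $L^\infty$ estimates for $u/d^s$, and the Hopf lemma, hold in quadratic mean over the translations of the domain.
\item Optimal $C^s$ regularity holds at almost every boundary point of almost every translate.
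\end{enumerate}

We first fix the notion of solution. Set
\[
\cE_A(u,v)=\frac12\iint_{\R^{2n}}\frac{(u(x)-u(y))(v(x)-v(y))}{|x-y|^{n+2s}}A(x,y)\,dx\,dy ,
\]
and let $X(U)$ be the space of functions in $H^s(\R^n)$ that vanish a.e.\ outside $U$.

\begin{definition}
Let $U$ be bounded and open and let $f\in L^{2n/(n+2s)}(U)$. The weak solution $G_Uf$ is the element of $X(U)$ with $\cE_A(G_Uf,\varphi)=\int f\varphi$ for all $\varphi\in X(U)$. The torsion function of $U$ is $w_U=G_U1$. The Green function $G_\Omega(x,y)$ is the kernel of $G_\Omega$. For $f\in L^1(\Omega)$, the solution of \eqref{eq.main} is $\int G_\Omega(\cdot,y)f(y)\,dy$.
\end{definition}

We write $A_h(x,y)=A(x+h,y+h)$. Replacing $A$ by $A_h$ amounts to moving $\Omega$ and $f$ by $h$ in the fixed medium $A$. The inner unit normal at $z\in\partial\Omega$ is $\nu(z)$, and $\bar x$ is any boundary point nearest to $x\in\Omega$. The notation $a\asymp b$ means $b/c\le a\le cb$.

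\begin{theorem}\label{thm.structure}
Let $A$ satisfy \eqref{cond.A}. There are Radon measures $\mu_\nu$ on $\R^n$, indexed by the unit vectors $\nu$, with the following properties.

\emph{(i)} For all $z\in\R^n$ and $r>0$, with constants depending only on $n,s,\Lambda$,
\[
\mu_\nu(B_{2r}(z))\le c\,\mu_\nu(B_r(z)),\qquad \mu_\nu(B_1(z))\asymp1 .
\]
If $A_h=A$, then $\mu_\nu$ is invariant under the translation by $h$.

\emph{(ii)} Let $\Omega$ be any bounded $C^{1,\alpha}$ domain, and put
\[
\Theta_\nu(z,r)=\left(\frac{\mu_\nu(B_r(z))}{r^n}\right)^{1/2},\qquad \Theta(x,r)=\Theta_{\nu(\bar x)}(\bar x,r).
\]
Then for all $x\neq y$ in $\Omega$, with constants depending only on $n,s,\Lambda,\Omega$,
\begin{align}
\frac{w_\Omega(x)}{d^s(x)}&\asymp\Theta(x,d(x)),\label{est.torsion}\\
\frac{G_\Omega(x,y)}{\mathbf G(x,y)}&\asymp\frac{\Theta(x,d(x))}{\Theta(x,d(x)+|x-y|)}\;\frac{\Theta(y,d(y))}{\Theta(y,d(y)+|x-y|)} .\label{est.green}
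\end{align}
\end{theorem}

\begin{remark}
It is a familiar consequence of the boundary Harnack principle that the Green function factors through some boundary profile; see \cite{BKK08} for $A\equiv1$. The new point is that the squared profiles belonging to different boundaries add up like a measure. The next three theorems are drawn from this additivity.
\end{remark}

Let $u_h$ and $G^h_\Omega$ be the solution and the Green function of \eqref{eq.main} with $A_h$ in place of $A$. Define
\[
\langle u\rangle(x)=\left(\int_{B_1}|u_h(x)|^2\,dh\right)^{1/2},\qquad I_\beta g(x)=\int\frac{g(y)}{|x-y|^{n-\beta}}\,dy .
\]

\begin{theorem}\label{thm.mean}
Let $A$ satisfy \eqref{cond.A}. There is $c=c(n,s,\Lambda,\Omega)$ such that, for $f\in L^1(\Omega)$ and $x\ne y$ in $\Omega$,
\begin{equation}\label{est.mean}
\int_{B_1}G^h_\Omega(x,y)\,dh\le c\,\mathbf G(x,y),\qquad \frac{\langle u\rangle(x)}{d^s(x)}\le c\,I_s|f|(x),
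\end{equation}
and, if $f\ge0$,
\begin{equation}\label{est.hopf}
\frac{\langle u\rangle(x)}{d^s(x)}\ge\frac1c\int_\Omega f\,d^{2s}\,dy .
\end{equation}
In particular, for every $q\in(1,n/s)$,
\begin{equation}\label{est.cz}
\|\langle u\rangle/d^s\|_{L^{\frac{nq}{n-sq}}(\Omega)}\le c_q\|f\|_{L^q(\Omega)},\qquad
\|\langle u\rangle/d^s\|_{L^\infty(\Omega)}\le c\|f\|_{L^{n/s,1}(\Omega)} .
\end{equation}
\end{theorem}

Taking expectations gives a statement for a fixed domain. No ergodicity or mixing is needed.

\begin{corollary}\label{cor.random}
Let $A$ be a jointly measurable random coefficient satisfying \eqref{cond.A}, such that $A_h$ has the same law as $A$ for every $h$. Then $\mathbb E\,G_\Omega\le c\,\mathbf G$, and the bounds for $\langle u\rangle$ in \eqref{est.mean}--\eqref{est.cz} hold for $(\mathbb E|u|^2)^{1/2}$.
\end{corollary}

\begin{remark}
The exponent $2$ in $\langle u\rangle$ is the only possible one. In Appendix \ref{app} we construct a uniformly continuous $A$ for which the upper bound fails for every larger exponent and the lower bound fails for every smaller one. Corollary \ref{cor.random} is a boundary relative of the interior annealed estimates of Delmotte and Deuschel \cite{DD05}, which also use stationarity only.
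\end{remark}

We next turn to a single coefficient and a single boundary point. Put $\Theta^*_\nu(z)=\sup_{0<r\le1}\Theta_\nu(z,r)$.

\begin{theorem}\label{thm.ae}
Let $A$ satisfy \eqref{cond.A}.

\emph{(i)} If $z\in\partial\Omega$ and $f\in L^\infty(\Omega)$, then
\[
\sup_{x\in\Omega}\frac{|u(x)|}{|x-z|^s}\le c(n,s,\Lambda,\Omega)\,\Theta^*_{\nu(z)}(z)\,\|f\|_{L^\infty(\Omega)} .
\]
For $f\equiv1$ the two sides are comparable.

\emph{(ii)} For all $\nu$, $z_0$ and $\lambda>0$ we have $|\{z\in B_1(z_0):\Theta^*_\nu(z)>\lambda\}|\le c(n,s,\Lambda)\lambda^{-2}$.

\emph{(iii)} For a.e.\ $h\in\R^n$ there is a subset of $\partial\Omega$ of full surface measure such that $u_h(x)=O(|x-z|^s)$ for every $z$ in this subset and every $f\in L^\infty(\Omega)$.
\end{theorem}

\begin{remark}
Part (i) is a necessary and sufficient condition for $C^s$ regularity at $z$, and it involves the domain only through the pair $(z,\nu(z))$. There is no matching Hopf lemma almost everywhere: for the coefficient of Appendix \ref{app}, part (iii) holds with $o$ in place of $O$.
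\end{remark}

The classical bounds correspond to $\mu_\nu\asymp dx$. For translation invariant $A$ this is immediate from Theorem \ref{thm.structure}(i). More generally we have the following.

\begin{theorem}\label{thm.dini}
Let $A$ satisfy \eqref{cond.A}. Consider the conditions
\begin{itemize}
\item[(D)] $|A_h-A|\le\omega(|h|)$ for all $h$, where $\omega$ is non-decreasing and $\int_0^1\omega(\rho)\frac{d\rho}\rho<\infty$;
\item[(P)] $A_h=A$ for all $h\in\mathbb Z^n$.
\end{itemize}
If \emph{(D)} holds, then
\begin{equation}\label{est.classical}
w_\Omega\asymp d^s,\qquad G_\Omega\asymp\mathbf G,\qquad |u|/d^s\le c\,I_s|f| .
\end{equation}
If \emph{(P)} holds, then the first two estimates hold for the coefficients $A(x/\varepsilon,y/\varepsilon)$, $0<\varepsilon\le1/4$, at points where $d\ge\varepsilon$. If both conditions hold, then all of \eqref{est.classical} holds for these coefficients throughout $\Omega$. The constants depend only on $n,s,\Lambda,\Omega$, and on $\omega$ when \emph{(D)} is used.
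\end{theorem}

\begin{remark}
For problem \eqref{eq.main}, the case (D) contains the $L^\infty$ estimate of \cite{BKK24}, adds the Hopf lemma, and extends the Green function bounds of \cite{KW24} from H\"older to Dini coefficients. The periodic case gives boundary estimates of Avellaneda--Lin type without correctors or a homogenized equation. We do not recover the VMO theorem of \cite{BKK24}, nor its differentiability results for $u/d^s$.
\end{remark}

The mechanism is not specific to nonlocal equations. For second order operators it shows that the singular examples of \cite{CFK81,MM80} are confined to a null set of boundaries.

\begin{theorem}\label{thm.local}
Let $n\ge3$, let $M$ be a real, symmetric, bounded, measurable and uniformly elliptic matrix field on $\R^n$, and let $\psi:\R^{n-1}\to\R$ be Lipschitz. For a.e.\ $t\in\R$, the elliptic measure of $-\mathrm{div}(MD\,\cdot\,)$ in $\{x_n>\psi(x')+t\}$ and surface measure are mutually absolutely continuous, and the Poisson kernel belongs to $L^2_{\mathrm{loc}}$.
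\end{theorem}

We outline the proofs. Let a hyperplane $\{x_n=t\}$ sweep through a ball, and let $u_t$ be the torsion function of the part above it. The spaces in which the $u_t$ live are nested. Hence the increments of $t\mapsto u_t$ are orthogonal, and
\[
\int_\R\cE_A(u_t-u_{t+r},u_t-u_{t+r})\,dt=\text{const}\cdot r
\]
for every $A$. The integrand is comparable to $r^{-2s}$ times the integral of the squared boundary profile over a strip of width $r$. So the mean square of the profile at height $r$, taken over all positions of the hyperplane, is of order $r^{2s}$. Two comparison arguments then show that the profile is multiplicative over scales, and that it does not notice a shift of the boundary by $r$ or a $C^{1,\alpha}$ bending. The normalized squared profile therefore behaves like a positive martingale in $r$, and $\mu_\nu$ is its limit.

The identity above is an integrated form of Hadamard's variational formula; see \cite{DFW21} for the fractional Laplacian. Translations are also behind the Rellich identity in \cite{JK81} and the method of Savar\'e \cite{Sav98}, and \cite{RW24} obtains the rate $d^s$ from energy comparisons in a free boundary problem. In those arguments the coefficient must be invariant, or regular, under translations. Here only the domain moves.

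Section \ref{sec2} collects preliminary facts and Section \ref{sec3} contains the comparison estimates. Theorems \ref{thm.structure}, \ref{thm.mean} and \ref{thm.ae} are proved in Section \ref{sec4}, and Theorem \ref{thm.dini} in Section \ref{sec5}. Section \ref{sec6} proves Theorem \ref{thm.local} and a mean estimate for the fractional $p$-Laplacian. The appendix shows sharpness.

\section{Preliminaries}\label{sec2}
Constants $c\ge1$ depend only on $n,s,\Lambda$ unless we say otherwise. We write $\cL=\cL_A$, $\cE=\cE_A$, $\cE(u)=\cE(u,u)$, $K(x,y)=A(x,y)|x-y|^{-n-2s}$ and $\cV=H^s(\R^n)+\R$. The letters $U,V$ denote bounded open sets. For $u\in\cV$, the inequality $\cL u\le g$ in $U$ means that $\cE(u,\varphi)\le\int g\varphi$ for all $0\le\varphi\in X(U)$. Half-balls are denoted by
\[
B^\nu_R(z)=\{x\in B_R(z):(x-z)\cdot\nu>0\},\qquad B_R^+(z)=B_R^{e_n}(z).
\]
For $u\ge0$ we use the tail
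\[
T_r(u;z)=\int_{\R^n}\frac{u(y)}{(r+|y-z|)^{n+2s}}\,dy .
\]
It changes by a bounded factor if $r$ does, or if $z$ moves by a bounded multiple of $r$. For a Lipschitz cutoff $\zeta$, expanding the square gives
\begin{equation}\label{eq.product}
\cE(\zeta u)=\cE(u,\zeta^2u)+\frac12\iint u(x)u(y)(\zeta(x)-\zeta(y))^2K(x,y)\,dx\,dy .
\end{equation}

We use the following standard facts.
\begin{itemize}
\item[(F1)] If $u,v\in\cV$, $\cL u\le\cL v$ in $U$ and $u\le v$ outside $U$, then $u\le v$. In particular the symmetric operator $G_U$ is positive and increases with $U$.
\item[(F2)] $|G_Uf|\le cI_{2s}|f|$, and $G_\Omega$ has a kernel which is continuous off the diagonal \cite{CK03,KKL23}. In particular $w_U\le c(\diam U)^{2s}$.
\item[(F3)] If $0\le u\in\cV$ and $\cL u\le m$ in $B_{2r}(z)$ for a constant $m\ge0$, then $u\le cr^{2s}(m+T_r(u;z))$ in $B_{7r/4}(z)$. Solutions with bounded right-hand side satisfy interior H\"older estimates. See \cite{DKP16,Coz17}.
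\item[(F4)] There is $\gamma=\gamma(n,s,\Lambda)>0$ such that $w_{H\cap B_r(z)}\le cr^{2s-\gamma}\dist(\cdot,\R^n\setminus H)^\gamma$ for every half-space $H$.
\item[(F5)] If $A_i\to A$ locally in measure, with $\Lambda$ fixed, then the corresponding solutions $G_Uf$ converge in $H^s(\R^n)$.
\end{itemize}
Fact (F4) is the boundary H\"older estimate \cite{KKP16,KLW26} in the convex set $U=H\cap B_r(z)$. Indeed, let $0\le\theta\le1$ be Lipschitz, with $\theta=0$ in $B_{2r}(z)$ and $\theta=1$ outside $B_{3r}(z)$. The solution of $\cL v=0$ in $U$ with exterior datum $\theta$ satisfies $r^{-2s}w_U/c\le v\le1$, and the estimate applies to $v$. Fact (F5) follows from dominated convergence and
\[
\cE(u_i-u)\le c\iint|A_i-A|^2|u(x)-u(y)|^2|x-y|^{-n-2s}\,dx\,dy .
\]
Since $h\mapsto A_h$ is continuous locally in measure, (F3) and (F5) justify the integrations over translations below.

\begin{lemma}\label{lem.sub}
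Let $0\le u\in\cV$ vanish in $B_{2r}(z)\setminus U$, and let $\cL u\le m$ in $U\cap B_{2r}(z)$ for a constant $m\ge0$. Then
\[
\sup_{B_{7r/4}(z)}u+r^{s-n/2}[u]_{H^s(B_r(z))}\le cr^{2s}(m+T_r(u;z)).
\]
\end{lemma}
\begin{proof}
Let $0\le\varphi\in X(B_{2r}(z))$, $k>0$ and $\chi=(\varphi-ku)_+$. Since $\cE(\chi)\le\cE(\varphi-ku,\chi)$, we have
\[
k\cE(u,\chi)\le\cE(\varphi,\chi)-\cE(\chi)\le\tfrac14\cE(\varphi).
\]
Also $\varphi-\chi=\min\{\varphi,ku\}\in X(U\cap B_{2r}(z))$. Hence $\cE(u,\varphi)\le m\int\varphi+\cE(\varphi)/(4k)$. Letting $k\to\infty$ gives $\cL u\le m$ in $B_{2r}(z)$, and (F3) bounds the supremum. The seminorm is then bounded by \eqref{eq.product}, with $\zeta=1$ on $B_r(z)$ and $\zeta$ supported in $B_{3r/2}(z)$.
\end{proof}

For measurable $A$, the operator need not map smooth functions to bounded ones. We obtain a usable cutoff from an obstacle problem.

\begin{lemma}\label{lem.cutoff}
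For every ball $B_r(z)$ there is $\eta\in X(B_r(z))$ such that $0\le\eta\le1$, $\eta=1$ in $B_{r/2}(z)$ and $\cL\eta\le c_0r^{-2s}$ in $B_r(z)$, where $c_0=c_0(n,s,\Lambda)$. In particular $w_{B_r(z)}\ge r^{2s}/c_0$ in $B_{r/2}(z)$.
\end{lemma}
\begin{proof}
By scaling we take $B_r(z)=B_1$. Let $\eta$ minimize $\frac12\cE(\eta)-c_0\int\eta$ among the functions in $X(B_1)$ that are at most $1$. Then $\eta\ge0$ and $\cL\eta\le c_0$ in $B_1$. Put $v=1-\eta$. If $0\le\zeta\le1$ is Lipschitz and supported in $B_1$, then $\eta+\zeta^2v$ is a competitor. The variational inequality and \eqref{eq.product} give
\begin{equation}\label{eq.obstacle}
\cE(\zeta v)+c_0\int\zeta^2v\le\frac12\iint v(x)v(y)(\zeta(x)-\zeta(y))^2K\,dx\,dy .
\end{equation}
Fix $x_0\in B_{1/2}$. Write $B^k=B_{2^{-k}}(x_0)$ and $b_k^2=|B^k|^{-1}\int_{B^k}v^2$. We claim that $b_k\le4^{1-k}$ for all $k\ge1$ if $c_0$ is large. This holds for $k=1$. Assume it holds up to $k$. Then
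\[
\int_{\R^n\setminus B^k}\frac{v(y)\,dy}{|y-x_0|^{n+2s}}\le c+c\sum_{j=1}^{k}4^{sj}4^{1-j}\le c .
\]
Take $\zeta=1$ on $B^{k+1}$, supported in $\frac34B^k$, with $|D\zeta|\le c2^k$. The right-hand side of \eqref{eq.obstacle} is at most $c4^{sk}\int_{B^k}v^2+c_1\int\zeta^2v$, and the last term is absorbed if $c_0\ge2c_1$. With $2^*=2n/(n-2s)$, the Sobolev inequality yields
\[
\left(\frac1{|B^{k+1}|}\int_{B^{k+1}}v^{2^*}\right)^{1/2^*}\le cb_k,\qquad \frac1{|B^{k+1}|}\int_{B^{k+1}}v\le\frac{c}{c_0}4^{sk}b_k^2\le\frac{c}{c_0}b_k .
\]
Interpolation gives $b_{k+1}\le cc_0^{-\theta}b_k$ with $\theta=\theta(n,s)>0$, and this is at most $b_k/4$ for large $c_0$. The claim follows. By Lebesgue differentiation, $v=0$ a.e.\ in $B_{1/2}$. The last assertion follows from (F1).
\end{proof}

The next lemma is a form of the known boundary Harnack principle \cite{BKK08,CC24}. We include a proof for weak solutions. We say that $U$ is \emph{thick at} $(z,r)$ if $(U\cap B_{4r}(z))\setminus\overline{B_r(z)}$ contains a closed ball of radius $r/2$.

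\begin{lemma}\label{lem.bhp}
Let $0\le u\in\cV$ and let $m\ge0$ be a constant.

\emph{(a)} If $u=0$ in $B_{2r}(z)\setminus U$ and $\cL u\le m$ in $U\cap B_{2r}(z)$, then
\[
u\le c\,(m+T_r(u;z))\,w_{U\cap B_r(z)}\quad\text{in }B_{r/2}(z).
\]

\emph{(b)} If $U$ is thick at $(z,r)$ and $\cL u\ge m$ in $U\cap B_{4r}(z)$, then
\[
u\ge c^{-1}(m+T_r(u;z))\,w_{U\cap B_r(z)} .
\]
\end{lemma}
\begin{proof}
We take $z=0$ and $r=1$, and write $T=T_1(\cdot\,;0)$ and $V=U\cap B_1$.

(a) Let $N=m+T(u)$, and let $\zeta$ be a cutoff equal to $1$ on $B_{3/2}$ and supported in $B_{7/4}$. Then $\zeta u\le cN$ by Lemma \ref{lem.sub}, and in $V$ we have
\[
\cL(\zeta u)\le m+\int(1-\zeta(y))u(y)K(\cdot,y)\,dy\le cN .
\]
With $\eta$ from Lemma \ref{lem.cutoff}, (F1) gives $\zeta u\le cN\big(1-\eta+(c_0+1)w_V\big)$. Finally, $1-\eta=0$ in $B_{1/2}$.

(b) Suppose that $W\subset B_4$ is open and $\cL u\ge m$ in $W$. If $0\le\zeta\le1$ is a cutoff equal to $1$ near $\overline W$, then $\cL(\zeta u)\ge m+T((1-\zeta)u)/c$ in $W$. We apply (F1) and let $\zeta$ decrease to $\mathbf 1_{\overline W}$, to get
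\[
u\ge\big(m+c^{-1}T(u\mathbf 1_{\R^n\setminus\overline W})\big)w_W .
\]
First let $W$ be the interior of the ball given by thickness. By Lemma \ref{lem.cutoff}, $u\ge T(u\mathbf 1_{\overline V})/c$ in $\frac12W$. Therefore $T(u\mathbf 1_{\R^n\setminus\overline V})\ge T(u)/c$. Now take $W=V$.
\end{proof}

We measure the size of the torsion function near $z$ at scale $r$ by
\[
S_U(z,r)=r^{2s}\big(1+T_r(w_U;z)\big).
\]
The definition, (F1), (F2) and the three lemmas give the following properties.
\begin{itemize}
\item[(S1)] $S_U(z,r)$ increases with $U$. It changes by a bounded factor if $r$ does, or if $z$ moves by a bounded multiple of $r$. Moreover $r^{2s}\le S_U(z,r)\le c(r+\diam U)^{2s}$.
\item[(S2)] $\sup_{B_r(z)}w_U\le cS_U(z,r)$. If $B_r(z)\subset U$, then $w_U(z)\asymp S_U(z,r)$.
\item[(S3)] $w_U\le cr^{-2s}S_U(z,r)\,w_{U\cap B_r(z)}$ in $B_{r/2}(z)$. If $U$ is thick at $(z,r)$, the two sides are comparable there.
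\end{itemize}
For the lower bound in (S2), note that $U$ is thick at $(z,r/4)$.

\begin{lemma}\label{lem.dual}
If $f\ge0$ is bounded and supported in $U\cap B_{r/2}(z)$, then
\[
T_r(G_Uf;z)\asymp r^{-n-2s}\int f\,w_{U\cap B_r(z)}\,dx .
\]
\end{lemma}
\begin{proof}
Let $g=(r+|\cdot-z|)^{-n-2s}$. By symmetry, $T_r(G_Uf;z)=\int f\,G_Ug$. By (F2) we have $G_Ug\le cr^{-n}$. So Lemma \ref{lem.bhp}(a) gives $G_Ug\le cr^{-n-2s}w_{U\cap B_r(z)}$ in $B_{r/2}(z)$. The reverse inequality follows from (F1).
\end{proof}

\section{Comparison estimates}\label{sec3}
We now show that $S_U(z,r)$ is stable, uniformly in $r$, under perturbations of the domain or the coefficient that are summable over the scales. Such stability is classical for second order operators; see \cite{Anc97}. Both proofs end with the same step. Suppose that nonnegative numbers satisfy
\begin{equation}\label{eq.gronwall}
m_0\le c,\qquad m_j\le cm_{j-1},\qquad \delta_j\le c\delta_{j-1},\qquad m_j\le c+c\sum_{k=0}^j\delta_km_k\qquad(1\le j\le J).
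\end{equation}
The term $k=j$ in the sum is bounded by a multiple of the term $k=j-1$. The discrete Gr\"onwall inequality then gives $m_J\le c'\exp(c'\sum_{k\le J}\delta_k)$, where $c'$ depends only on $c$.

Let $N\ge1$, $\alpha\in(0,1]$ and $r\in(0,1]$, and put $\sigma(x)=r+N|x-z|^{1+\alpha}$. We call an open set $U\subset B_N(z)$ \emph{admissible for} $(z,\nu,r)$ if, for all $x\in B_{1/N}(z)$,
\[
(x-z)\cdot\nu>\sigma(x)\ \Longrightarrow\ x\in U,\qquad (x-z)\cdot\nu\le-\sigma(x)\ \Longrightarrow\ x\notin U .
\]

\begin{lemma}\label{lem.domain}
If $U$ and $U'$ are admissible for $(z,\nu,r)$, then $S_U(z,r)\asymp S_{U'}(z,r)$, with constants depending only on $n,s,\Lambda,\alpha,N$.
\end{lemma}
\begin{proof}
We take $z=0$ and $\nu=e_n$. We may assume that $U=\{x\in B_{1/N}:x_n>\sigma(x)\}$, which is the smallest admissible set. Then $U\subset U'$, and only the upper bound for $S_{U'}$ needs proof.

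Fix $r_0=r_0(\alpha,N)$ with $4r_0\le1/N$ and $4N(4r_0)^\alpha\le1/8$, and let $r_k=2^{-k}r_0$. If $r_0<8r$, the claim follows from (S1). Otherwise let $J$ be the last index with $r_J\ge8r$. For $k\le J$ we have
\[
\sigma\le\epsilon_kr_k\quad\text{in }B_{4r_k},\qquad\text{where }\ \epsilon_k=\frac r{r_k}+4N(4r_k)^\alpha\le\frac14 .
\]
Thus $U$ is thick at $(0,r_k)$ and contains $B_{r_k/2}(r_ke_n)$. Also $\sum_{k\le J}\epsilon_k^\gamma\le c$. Put $u=w_U$, $u'=w_{U'}$, $a_k=S_U(0,r_k)$ and $a_k'=S_{U'}(0,r_k)$. By (S1) and (S2), $a_k\asymp u(r_ke_n)$ and $a_k'\asymp u'(r_ke_n)$.

The set $U'\cap B_{r_k}$ lies in the half-space $\{x_n>-\epsilon_kr_k\}$, while $x_n\le\epsilon_kr_k$ in $B_{r_k}\setminus U$. So (S3) and (F4) give
\begin{equation}\label{eq.gap}
u'\le c\,\epsilon_k^\gamma a_k'\quad\text{in }B_{r_{k+1}}\setminus U .
\end{equation}
Let $0\le\theta_k\le1$ be Lipschitz, with $\theta_k=0$ in $B_{r_{k+3}}$ and $\theta_k=1$ outside $B_{r_{k+2}}$. Let $v_k$ solve $\cL v_k=0$ in $U$ with $v_k=\theta_k$ outside $U$. Then $0\le v_k\le1$. Lemma \ref{lem.bhp}(a) at radius $r_{k+4}$, followed by (S3), gives
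\[
v_k\le cr_k^{-2s}w_{U\cap B_{r_k}}\le cu/a_k\quad\text{in }B_{r_{k+5}} .
\]
Hence
\begin{equation}\label{eq.harm}
v_k(r_je_n)\le c\,a_j/a_k\qquad(k\le j\le J),
\end{equation}
the case $j\le k+5$ being trivial.

Let $1\le j\le J$. We have $\cL(u'-u)=0$ in $U$, and $u'\le c$ everywhere. By \eqref{eq.gap}, the inequality
\[
u'-u\le cv_0+c\sum_{k<j}\epsilon_k^\gamma a_k'v_k+c\,\epsilon_j^\gamma a_j'
\]
holds outside $U$. By (F1) it holds in $U$. We evaluate it at $r_je_n$ and use \eqref{eq.harm} and $a_0\asymp1$. This gives \eqref{eq.gronwall} with $m_j=a_j'/a_j$ and $\delta_k=\epsilon_k^\gamma$. So $a_J'\le ca_J$, and $r_J\asymp r$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem.coeff}
Let $A$ and $A'$ satisfy \eqref{cond.A}. Suppose that $|A-A'|\le\omega(\rho)$ in $B_\rho(z)\times B_\rho(z)$ for all $\rho\le1$, where $\omega$ is non-decreasing and $\int_0^1\omega(\rho)\frac{d\rho}{\rho}<\infty$. Let $U=B_1^\nu(z)$, and let $S'_U$ be formed with $A'$. Then $S_U(z,r)\asymp S_U'(z,r)$ for $0<r\le1$, with constants depending only on $n,s,\Lambda,\omega$.
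\end{lemma}
\begin{proof}
We take $z=0$, $\nu=e_n$ and $r_k=2^{-k-2}$. Let $u,u'$ be the two torsion functions, and put $a_k=S_U(0,r_k)$ and $a_k'=S_U'(0,r_k)$. Fix $j\ge1$. Let $f$ be the indicator of $B_{r_j/8}(r_je_n/4)$, normalized so that $\int f=1$. Let $g=G_Uf$, formed with $A$. By (S2), $\int fu\asymp a_j$ and $\int fu'\asymp a_j'$. Since $\int fu=\int g=\cE_{A'}(g,u')$,
\begin{equation}\label{eq.resolvent}
\int f(u'-u)=\cE_A(g,u')-\cE_{A'}(g,u')\le\iint|A-A'|\,\frac{|g(x)-g(y)|\,|u'(x)-u'(y)|}{|x-y|^{n+2s}}\,dx\,dy .
\end{equation}
Lemma \ref{lem.dual}, (S3) and Lemma \ref{lem.sub} give, for $k\le j$,
\begin{equation}\label{eq.scales}
T_{r_k}(g;0)\le cr_k^{-n}\frac{a_j}{a_k},\qquad \sup_{B_{2r_k}}u'+r_k^{s-n/2}[u']_{H^s(B_{2r_k})}\le ca_k' .
\end{equation}
We split the double integral in \eqref{eq.resolvent} according to the size of $\max\{|x|,|y|\}$, which by symmetry we take to be $|x|$.

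\emph{The region $|x|<r_j$.} By (F2), $\cE(g)=\int fg\le cr_j^{2s-n}$. By the Cauchy--Schwarz inequality, this region contributes at most $c\,\omega(r_j)a_j'$.

\emph{The region $r_{k+1}\le|x|<r_k$, where $k<j$.} The pairs with $|x-y|\le r_k/40$ lie in boundedly many sets $B\times B$, where $B$ has radius $r_k/20$ and $f=0$ in $2B$. Lemma \ref{lem.sub} and \eqref{eq.scales} give $[g]_{H^s(B)}\le cr_k^{s-n/2}a_j/a_k$. So these pairs contribute at most $c\,\omega(r_k)a_ja_k'/a_k$. The remaining pairs contribute at most $c\,\omega(r_k)r_k^{-2s}a_k'\int_{B_{r_k}}g$, which has the same bound by \eqref{eq.scales}.

\emph{The region $|x|\ge r_0$.} Both $g$ and $u'$ vanish outside $B_1$. The same two estimates at unit scale give the bound $ca_j$.

We add these bounds and divide by $a_j$. This gives \eqref{eq.gronwall} with $m_j=a_j'/a_j$ and $\delta_k=\omega(r_k)$. Hence $a_j'\le ca_j$ for all $j$. Exchanging $A$ and $A'$ completes the proof.
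\end{proof}

\section{The case of measurable coefficients}\label{sec4}
\subsection{Problems in half-balls}
For $0<r\le R$ we define the boundary profile
\[
\Phi^\nu_R(z,r)=S_{B_R^\nu(z)}(z,r),\qquad \Phi^\nu=\Phi^\nu_1 .
\]
It is continuous in $z$ by (F5). Replacing $A$ by $A_h$ replaces $z$ by $z+h$. By (S1) and (S2),
\begin{equation}\label{eq.value}
\Phi^\nu_R(z,r)\asymp w_{B^\nu_R(z)}(z+\tau\nu)\qquad\text{if }r/2\le\tau\le r\le R/2 .
\end{equation}
The profile is multiplicative over scales:
\begin{equation}\label{eq.cocycle}
\Phi^\nu(z,r)\asymp R^{-2s}\,\Phi^\nu(z,R)\,\Phi^\nu_R(z,r)\qquad\text{if }r\le R\le1/4 .
\end{equation}
For $r\le R/4$ this is (S3) at radius $R$, evaluated at $z+r\nu$. For $r>R/4$ it follows from (S1). Finally,
\begin{equation}\label{eq.shift}
\Phi^\nu(z,r)\asymp\Phi^{\tilde\nu}(\tilde z,r)\qquad\text{if }|z-\tilde z|\le r\text{ and }|\nu-\tilde\nu|\le r .
\end{equation}
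Indeed, if $r\le1/2$, both half-balls are admissible for $(z,\nu,2r)$ with $N=2$ and $\alpha=1$, so Lemma \ref{lem.domain} applies. If $r>1/2$, both sides are comparable to $1$.

The following conservation law is the main step of the paper.

\begin{lemma}\label{lem.conserve}
For all $z_0$, $\nu$ and $0<r\le R/8$,
\[
R^{-n}\int_{B_R(z_0)}\Phi^\nu_R(z,r)^2\,dz\asymp R^{2s}r^{2s} .
\]
\end{lemma}
\begin{proof}
By a rigid motion and a scaling we take $z_0=0$, $\nu=e_n$ and $R=1$. We write $\Phi=\Phi^{e_n}$ and
\[
P(t)=\int_{\{z'\,:\,(z',t)\in B_1\}}\Phi((z',t),r)^2\,dz' .
\]
For a ball $V$, put $V_t=V\cap\{x_n>t\}$, $u_t=w_{V_t}$ and $E(t)=\int u_t=\cE(u_t)$. Since $X(V_{t+r})\subset X(V_t)$, the function $u_{t+r}$ is the $\cE$-orthogonal projection of $u_t$ onto $X(V_{t+r})$. Therefore $\cE(u_t-u_{t+r})=E(t)-E(t+r)$. The function $E$ is monotone, equals $\int w_V$ near $-\infty$, and vanishes near $+\infty$. Hence
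\begin{equation}\label{eq.hadamard}
\int_\R\cE(u_t-u_{t+r})\,dt=r\int w_V\,dx .
\end{equation}
For the two balls used below, $\int w_V\asymp1$ by (F2) and Lemma \ref{lem.cutoff}.

\emph{Upper bound.} Take $V=B_2$. The function $u_t-u_{t+r}$ vanishes in $\{x_n<t\}$ and equals $u_t$ in $\{t<x_n<t+r\}$. Keeping only the pairs with one point in each of these sets, we find
\[
\cE(u_t-u_{t+r})\ge\frac{r^{-2s}}{c}\int_{\{t<x_n<t+r\}}u_t^2\,dx .
\]
If $z=(z',t)\in B_1$, then $B_1^+(z)\subset V_t$. So $u_t(z+\tau e_n)\ge\Phi(z,r)/c$ for $r/2\le\tau\le r$, by (F1) and \eqref{eq.value}. Thus $\cE(u_t-u_{t+r})\ge r^{1-2s}P(t)/c$, and \eqref{eq.hadamard} gives $\int P\,dt\le cr^{2s}$.

\emph{Lower bound.} Take $V=B_{1/4}$. Let $\zeta=\zeta(x_n)$ equal $1$ for $x_n\le t+r$, vanish for $x_n\ge t+2r$, and be affine in between. Then $(1-\zeta)u_t\in X(V_{t+r})$, so $\cE(u_t-u_{t+r})\le\cE(\zeta u_t)$ by the projection property. With $\Sigma=V_t\cap\{x_n<t+2r\}$, identity \eqref{eq.product} gives
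\[
\cE(\zeta u_t)\le\int_\Sigma u_t(x)\left(1+\int u_t(y)\min\Big\{1,\frac{|x-y|^2}{r^2}\Big\}K(x,y)\,dy\right)dx .
\]
For $x\in\Sigma$ let $z=(x',t)$. Then $|x-z|<2r$, $z\in B_{1/2}$ and $V_t\subset B_1^+(z)$. So $u_t\le W:=w_{B_1^+(z)}$. By (S1) and (S2) we have $u_t(x)\le c\Phi(z,r)$, and the bracket is at most
\[
1+cr^{-2s}\sup_{B_{3r}(z)}W+cT_r(W;z)\le cr^{-2s}\Phi(z,r).
\]
Thus $\cE(u_t-u_{t+r})\le cr^{1-2s}P(t)$, and \eqref{eq.hadamard} gives $\int P\,dt\ge r^{2s}/c$.
\end{proof}

\begin{lemma}\label{lem.measure}
There are Radon measures $\mu_\nu$ that satisfy Theorem \ref{thm.structure}(i) and
\begin{equation}\label{eq.measure}
r^s\Theta_\nu(z,r)\asymp\Phi^\nu(z,r)\quad\text{for }r\le1,\qquad \Theta_\nu(z,r)\asymp1\quad\text{for }r\ge1/4 .
\end{equation}
\end{lemma}
\begin{proof}
Put $Y_r(z)=r^{-2s}\Phi^\nu(z,r)^2$, and let $8r\le R\le1/4$. By \eqref{eq.cocycle}, \eqref{eq.shift} and Lemma \ref{lem.conserve},
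\begin{equation}\label{eq.martingale}
\int_{B_R(z_0)}Y_r\,dz\asymp r^{-2s}R^{-4s}\Phi^\nu(z_0,R)^2\int_{B_R(z_0)}\Phi^\nu_R(z,r)^2\,dz\asymp R^nY_R(z_0).
\end{equation}
The constants do not depend on $r/R$. Taking $R=1/4$, we see that the measures $Y_r\,dz$ are locally uniformly bounded. Let $\mu_\nu$ be their weak limit along a sequence $r\to0$. We pass to the limit in \eqref{eq.martingale}, using the open ball $B_R(z_0)$ for the upper bound and the closed ball of radius $R/2$ for the lower bound. Together with (S1), this gives
\[
\mu_\nu(B_R(z_0))\asymp R^nY_R(z_0)\qquad(R\le1/4).
\]
In particular all balls of radius $1/4$ have measure comparable to $1$. By covering and packing, $\mu_\nu(B_R(z_0))\asymp R^n$ for $R\ge1/4$. This proves \eqref{eq.measure}, and doubling follows from (S1). If $A_h=A$, then each $Y_r$ is invariant under the translation by $h$, and so is $\mu_\nu$.
\end{proof}

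\subsection{Proofs of the main theorems}
From now on the constants may also depend on $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm.structure}]
It remains to prove (ii). Since $\Omega$ is a bounded $C^{1,\alpha}$ domain, there is $N$ such that $\Omega$ and $B_1^{\nu(z)}(z)$ are admissible for $(z,\nu(z),r)$, for all $z\in\partial\Omega$ and $r\le1$. Lemma \ref{lem.domain} and \eqref{eq.measure} give
\begin{equation}\label{eq.SOmega}
S_\Omega(z,r)\asymp r^s\Theta_{\nu(z)}(z,r)\qquad\text{for }z\in\partial\Omega,\quad 0<r\le1+2\diam\Omega .
\end{equation}
Here both sides are comparable to $1$ when $r\ge1$. By (S1) and (S2), $w_\Omega(x)\asymp S_\Omega(\bar x,d(x))$. This proves \eqref{est.torsion}.

There is $\rho_0>0$ such that $\Omega$ is thick at $(x,\rho)$ for all $x\in\Omega$ and $\rho\le\rho_0$; one may use the ball centered at $x+3\rho\nu(\bar x)$. Given $x\ne y$, let $\rho=|x-y|\min\{1/8,\rho_0/\diam\Omega\}$. Let $f\ge0$ be bounded and supported in $\Omega\cap B_{\rho/2}(y)$. Then $\cL G_\Omega f=0$ in $\Omega\cap B_{4\rho}(x)$, and $T_\rho(\cdot\,;x)\asymp T_\rho(\cdot\,;y)$. Lemmas \ref{lem.bhp} and \ref{lem.dual} give
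\[
G_\Omega f(x)\asymp T_\rho(G_\Omega f;y)\,w_{\Omega\cap B_\rho(x)}(x)\asymp\rho^{-n-2s}\,w_{\Omega\cap B_\rho(x)}(x)\int f\,w_{\Omega\cap B_\rho(y)} .
\]
Letting $f$ tend to the Dirac mass at $y$, we obtain
\begin{equation}\label{eq.factor}
G_\Omega(x,y)\asymp|x-y|^{2s-n}\Psi(x)\Psi(y),\qquad \Psi(x):=\rho^{-2s}w_{\Omega\cap B_\rho(x)}(x)\le c .
\end{equation}
By (S3), $\Psi(x)\asymp w_\Omega(x)/S_\Omega(x,\rho)$. This implies
\begin{equation}\label{eq.Psi}
\Psi(x)\asymp\frac{w_\Omega(x)}{S_\Omega(\bar x,d(x)+|x-y|)}\asymp\left(\frac{d(x)}{d(x)+|x-y|}\right)^s\frac{\Theta(x,d(x))}{\Theta(x,d(x)+|x-y|)} .
\end{equation}
Indeed, if $\rho\ge d(x)$, the first comparison follows from (S1). If $\rho<d(x)$, both of its sides are comparable to $1$ by (S1) and (S2). The second comparison follows from \eqref{eq.SOmega} and \eqref{est.torsion}. The same holds at $y$, and \eqref{est.green} follows.
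\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.mean} and Corollary \ref{cor.random}]
We first show that
\begin{equation}\label{eq.average}
\int_{B_1(z_0)}\frac{\Theta_\nu(z,r)^2}{\Theta_\nu(z,R)^2}\,dz\asymp1\qquad\text{for all }z_0\text{ and }0<r\le R .
\end{equation}
Let $B$ be a ball of radius $R$. By Fubini's theorem and doubling,
\[
\int_B\mu_\nu(B_r(z))\,dz=\int|B_r(y)\cap B|\,d\mu_\nu(y)\asymp r^n\mu_\nu(B).
\]
Moreover $\mu_\nu(B_R(z))\asymp\mu_\nu(B)$ for $z\in B$. So the integrand in \eqref{eq.average} has average comparable to $1$ over $B$. For $R\le1$, \eqref{eq.average} follows by covering and packing. The case $R>1$ reduces to this one, since $\Theta_\nu\asymp1$ at all scales larger than $1$.

By \eqref{eq.measure}, the function $\Theta_\nu(z,r)$ of the coefficient $A_h$ is comparable to the function $\Theta_\nu(z+h,r)$ of $A$. Let $\Psi_h$ be the factor in \eqref{eq.factor} for $A_h$. Then \eqref{est.torsion}, \eqref{eq.Psi} and \eqref{eq.average} give
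\[
\langle w_\Omega\rangle(x)\asymp d^s(x),\qquad \left(\int_{B_1}\Psi_h(x)^2\,dh\right)^{1/2}\asymp\left(\frac{d(x)}{d(x)+|x-y|}\right)^s .
\]
The first estimate in \eqref{est.mean} now follows from \eqref{eq.factor} and the Cauchy--Schwarz inequality. If we use $\Psi_h(y)\le c$ instead, we get
\[
\left(\int_{B_1}G^h_\Omega(x,y)^2\,dh\right)^{1/2}\le c\,d^s(x)\,|x-y|^{s-n} .
\]
Minkowski's inequality gives the second estimate in \eqref{est.mean}. The mapping properties of $I_s$ give \eqref{est.cz}.

Next, \eqref{eq.Psi} and (S1) show that $\Psi\ge w_\Omega/c$, and Lemma \ref{lem.cutoff} shows that $w_\Omega\ge d^{2s}/c$. Hence $G_\Omega(x,y)\ge w_\Omega(x)d^{2s}(y)/c$ for every coefficient. This proves \eqref{est.hopf}.

For the corollary, stationarity and Fubini's theorem give $\mathbb E\langle u\rangle^2=|B_1|\,\mathbb E|u|^2$, and likewise for the Green function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ae}]
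For $z\in\partial\Omega$ and $r\le1$, the set $\Omega\cap B_r(z)$ contains a ball of radius $r/c$. By (S1), (S2) and \eqref{eq.SOmega},
\begin{equation}\label{eq.sup}
\sup_{B_r(z)}w_\Omega\asymp r^s\Theta_{\nu(z)}(z,r).
\end{equation}
Since $|u|\le\|f\|_{L^\infty}w_\Omega$, $w_\Omega\le c$ and $\Theta_\nu^*\ge1/c$, part (i) follows.

In $B_1(z_0)$, the function $(\Theta_\nu^*)^2$ is at most a multiple of the Hardy--Littlewood maximal function of the restriction of $\mu_\nu$ to $B_2(z_0)$. This restriction has mass at most $c$, so the weak type $(1,1)$ inequality gives (ii).

For (iii), consider the set of pairs $(h,z)\in\R^n\times\partial\Omega$ such that the torsion function of $\Omega$ for $A_h$ is not $O(|x-z|^s)$. It is a Borel set by (F3) and (F5). For fixed $z$, its section is $\{h:\Theta^*_{\nu(z)}(z+h)=\infty\}$, which is null by (ii). Fubini's theorem finishes the proof.
\end{proof}

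\section{The case of continuous or periodic coefficients}\label{sec5}
\begin{proof}[Proof of Theorem \ref{thm.dini}]
Note that $\mathbf G(x,y)\le d^s(x)|x-y|^{s-n}$. By Theorem \ref{thm.structure}, it therefore suffices to prove $\Theta_\nu(z,r)\asymp1$ in the relevant range of $r$.

Assume (D) and fix $z$. As in \cite{KW24,BKK24}, consider the frozen coefficient
\[
A'(x,y)=\tfrac12\big(A(z+x-y,z)+A(z+y-x,z)\big).
\]
It satisfies \eqref{cond.A} and is translation invariant. By Theorem \ref{thm.structure}(i), its measures are multiples of Lebesgue measure with factors comparable to $1$. So its profile is comparable to $r^s$, by \eqref{eq.measure}. Condition (D) with $h=z-y$ and $h=z-x$ gives $|A-A'|\le\omega(\rho)$ in $B_\rho(z)\times B_\rho(z)$. Lemma \ref{lem.coeff} yields $\Phi^\nu(z,r)\asymp r^s$, that is, $\Theta_\nu\asymp1$.

Assume (P), and let $\mu_\nu$ and $\Phi^\nu$ now refer to $A(x/\varepsilon,y/\varepsilon)$. The measure $\mu_\nu$ is $\varepsilon\mathbb Z^n$-periodic and $\mu_\nu(B_1)\asymp1$. So every period cell has mass comparable to $\varepsilon^n$. By doubling, $\Theta_\nu(z,r)\asymp1$ for $r\ge\varepsilon$.

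If (D) also holds, the first part and scaling give $\Phi_\varepsilon^\nu(z,r)\asymp\varepsilon^sr^s$ for $r\le\varepsilon$. Since $\Phi^\nu(z,\varepsilon)\asymp\varepsilon^s$, \eqref{eq.cocycle} gives $\Phi^\nu(z,r)\asymp r^s$ for these $r$ as well.
\end{proof}

\begin{remark}
Invariance in one direction already gives an $L^2$ estimate on a fixed boundary. Suppose that $A_{te_n}=A$ for all $t$. Then $\Theta_{e_n}(z,r)$ does not depend on $z_n$. Let $0\le u\in\cV$ satisfy $\cL u=0$ in $B_5^+$ and vanish in the rest of $B_5$. Lemma \ref{lem.bhp}, \eqref{eq.value}, \eqref{eq.measure} and \eqref{eq.average} give
\[
\int_{|z'|<1}\Big(\frac{u(z',r)}{r^s}\Big)^2dz'\asymp T_1(u;0)^2\qquad(0<r\le1/4).
\]
The map $x\mapsto(x',x_n-\psi(x'))$ preserves this class of coefficients, up to a change of $\Lambda$. So the corresponding estimate holds above every Lipschitz graph. This is a nonlocal counterpart of the Rellich estimate in \cite{JK81}; compare \cite{CFR26} for the fractional Laplacian.
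\end{remark}

\section{Other operators}\label{sec6}
\subsection{Second order equations}
For second order operators, elliptic measure provides a second conservation law, for the first power of the profile. Together the two laws exclude the singular behavior of Appendix \ref{app}.

\begin{proof}[Proof of Theorem \ref{thm.local}]
Flattening the graph preserves the assumptions on $M$, so we take $\psi=0$. Constants now depend on $n$ and the ellipticity. Let $H_t=\{x_n>t\}$. A change of pole multiplies elliptic measure by a factor bounded above and below. After a translation, it therefore suffices to prove the assertions on $B_1\cap\partial H_t$, for the elliptic measure $\omega_t$ of $H_t$ with pole $20e_n$. Let $g_t$ be the Green function of $H_t$ with this pole, and put
\[
\kappa_r(z)=r^{-1}g_{z_n}(z+re_n).
\]
We use the following classical estimates \cite{CFMS81,Ken94}. Let $z\in B_2$ and $r\le R\le1$, and let $v\ge0$ be a solution in $B^+_{4R}(z)$ that vanishes on the flat part of the boundary. Then
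\begin{gather}
\omega_{z_n}(B_r(z))\asymp r^{n-1}\kappa_r(z),\label{l.1}\\
v(z+re_n)\asymp\frac{r\kappa_r(z)}{R\kappa_R(z)}\,v(z+Re_n),\label{l.2}\\
v(x)\le c\Big(\frac{x_n-z_n}{R}\Big)^\gamma v(z+Re_n)\quad\text{for }x\in B^+_{2R}(z).\label{l.3}
\end{gather}

\emph{Step 1: $\kappa_r(z)\asymp\kappa_r(\tilde z)$ if $z,\tilde z\in B_1$ and $|z-\tilde z|\le r\le1$.} Horizontal shifts are covered by the Harnack inequality. For a vertical shift, let $t=z_n$ and $0<\delta\le r$. For $r_k=2^{-k}\ge r$, put $a_k=g_t(z+r_ke_n)$ and $a_k'=g_{t-\delta}(z+r_ke_n)$. Then $a_k\le a_k'$ and $a_0\asymp a_0'\asymp1$.

The function $g_{t-\delta}-g_t$ is a bounded solution in $H_t$ with boundary values $g_{t-\delta}$. These values are at most $c$ on $\partial H_t$. By \eqref{l.3}, they are at most $c(r/r_k)^\gamma a_k'$ on $\partial H_t\cap B_{r_k}(z)$. By \eqref{l.2}, the elliptic measure of $\partial H_t\setminus B_{r_{k+1}}(z)$ seen from $z+r_je_n$ is at most $ca_j/a_k$ for $k\le j$. Hence
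\[
a_j'\le ca_j+c\sum_{k\le j}(r/r_k)^\gamma a_k'\,a_j/a_k .
\]
Now \eqref{eq.gronwall} gives $a_j'\le ca_j$, and the Harnack inequality concludes the step.

\emph{Step 2: two moments.} Let $B=B_R(z_0)\subset B_1$ and $r\le R/4$. We claim that
\begin{equation}\label{l.moments}
\int_B\kappa_r\,dz\ge c^{-1}|B|\,\kappa_R(z_0),\qquad \int_B\kappa_r^2\,dz\le c\,|B|\,\kappa_R(z_0)^2 .
\end{equation}
Let $|t-(z_0)_n|\le R/4$. By \eqref{l.1}, Fubini's theorem and Step 1, the integral of $\kappa_r$ over $B\cap\partial H_t$ is at least
\[
c^{-1}\omega_t\big(B_{R/2}(z_0',t)\big)\ge c^{-1}R^{n-1}\kappa_R(z_0).
\]
Integrating in $t$ gives the first inequality.

For the second, let $f$ be the indicator of $B_R(z_0+10Re_n)$. Let $v_t\in H^1_0(B_{20R}(z_0)\cap H_t)$ solve $-\mathrm{div}(MDv_t)=f$. Since $M$ is symmetric, the argument for \eqref{eq.hadamard} applies, and it gives
\[
\int_\R\int_{\{t<x_n<t+r\}}|Dv_t|^2\,dx\,dt\le cr\int fv_{-\infty}\,dx\le crR^{n+2} .
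\]
For $z\in B$, the weak Harnack inequality gives $v_{z_n}(z+Re_n)\ge R^2/c$. So \eqref{l.2} and Step 1 give
\[
v_{z_n}(z+re_n)\ge c^{-1}rR\,\kappa_r(z)/\kappa_R(z_0).
\]
On the other hand, $v_t(z',t+r)^2\le r\int_t^{t+r}|Dv_t(z',\tau)|^2\,d\tau$. Integrating over $B$ proves the second inequality.

\emph{Step 3: conclusion.} By \eqref{l.moments} and Fatou's lemma, for a.e.\ $t$ the functions $\kappa_{2^{-i}}(\cdot,t)$ are bounded in $L^2(B_1\cap\partial H_t)$ along a subsequence. By \eqref{l.1}, they are comparable to mollifications of $\omega_t$. So for these $t$ the measure $\omega_t$ has a density $k_t\in L^2(B_1\cap\partial H_t)$, and $k_t\asymp\limsup_i\kappa_{2^{-i}}(\cdot,t)$ a.e.

By \eqref{l.moments} and the Paley--Zygmund inequality, $|\{z\in B:\kappa_r(z)\ge\kappa_R(z_0)/c\}|\ge|B|/c$ for all $r\le R/4$. Hence the set $\{\limsup_i\kappa_{2^{-i}}>0\}$ fills a fixed proportion of every ball $B\subset B_1$. By the Lebesgue density theorem it has full measure in $B_1$. Thus $k_t>0$ a.e., for a.e.\ $t$.
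\end{proof}

\subsection{The fractional $p$-Laplacian}
The conservation law does not need linearity. We do not prove a nonlinear version of Theorem \ref{thm.structure}, but in convex domains the mean upper bound needs only the comparison principle.

\begin{proposition}
Let $1<p<\infty$, let $A$ satisfy \eqref{cond.A}, let $D$ be a bounded convex domain, and let $|f|\le1$. Let $u_h$ minimize
\[
\frac1{2p}\iint\frac{|v(x)-v(y)|^p}{|x-y|^{n+sp}}A_h(x,y)\,dx\,dy-\int fv\,dx
\]
among the $v\in W^{s,p}(\R^n)$ that vanish outside $D$. Then, for $x\in D$,
\[
\int_{B_1}|u_h(x)|^p\,dh\le c(n,s,p,\Lambda,\diam D)\,\dist(x,\partial D)^{sp} .
\]
\end{proposition}
\begin{proof}
Put $\delta=\dist(x,\partial D)$ and $r=2\delta$. After a rotation, $D\subset\{y_n>x_n-\delta\}$. Let $V=B_{1+\diam D}(x)$. Let $v_t$ be the minimizer in $V\cap\{y_n>t\}$ for the coefficient $A$ and the datum $1$, and let $F(t)$ be the minimal value. Then $F$ is non-decreasing and $-c\le F\le0$. Write $a=v_t(y)-v_t(\tilde y)$ and $b=v_{t+r}(y)-v_{t+r}(\tilde y)$. The Euler--Lagrange equation for $v_t$ gives
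\[
F(t+r)-F(t)=\frac1{2p}\iint\big(|b|^p-|a|^p-p|a|^{p-2}a(b-a)\big)\frac{A(y,\tilde y)\,dy\,d\tilde y}{|y-\tilde y|^{n+sp}} .
\]
The bracket is nonnegative, and it equals $(p-1)v_t(y)^p$ when $\tilde y_n<t<y_n<t+r$. Integrating in $t$, we find
\[
\int_\R\int_{\{t<y_n<t+r\}}v_t^p\,dy\,dt\le cr^{1+sp} .
\]
If $\delta<x_n+h_n-t<2\delta$, then $D+h\subset V\cap\{y_n>t\}$, so $|u_h(x)|\le v_t(x+h)$ by comparison. We raise this to the power $p$ and integrate over these $t$ and over $h\in B_1$.
\end{proof}

\appendix
\section{A sharpness example}\label{app}

\begin{proposition}
There is a uniformly continuous symmetric coefficient with $1\le A\le2$ such that every $\mu_\nu$ is singular with respect to Lebesgue measure. For this coefficient, let $\Omega$ be any bounded $C^{1,\alpha}$ domain, $f\equiv1$, $z\in\partial\Omega$ and $Q_r(h)=r^{-s}u_h(z+r\nu(z))$. Then, as $r\to0$,
\[
Q_r\to0\ \text{a.e.},\qquad \int_{B_1}Q_r^q\,dh\to0\ \text{ if }0<q<2,\qquad \int_{B_1}Q_r^q\,dh\to\infty\ \text{ if }q>2 .
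\]
\end{proposition}
\begin{proof}
All coefficients in this proof are symmetric and take values in $[1,2]$.

\emph{Step 1: a model with a different exponent.} Fix $\delta\in(0,1)$, and let $A^*=1+\delta\mathbf 1_{\{x_ny_n<0\}}$. For $0<\beta<2s$ and $x_n>0$, homogeneity gives
\[
\cL_{A^*}(x_n)_+^\beta=(\lambda(\beta)+c_*\delta)\,x_n^{\beta-2s}.
\]
Here $c_*>0$, and $\lambda(\beta)$ is the constant for $A\equiv1$. It is continuous in $\beta$ and vanishes at $\beta=s$. Choose $\beta\in(s,2s)$ so that the bracket is positive. Comparison with $(x_n)_+^\beta$, cut off outside $B_2$, gives $w_{B_1^+}\le C_\delta\,(x_n)_+^\beta$. By \eqref{eq.value}, there is $r=r_\delta\in(0,1/4)$ with $\Phi^{e_n}(0,r)<\delta r^s$ for $A^*$.

\emph{Step 2: a continuous building block.} Let $F_R=\{(x,y)\in B_R\times B_R:|x-y|>1/R\}$ for integers $R\ge2$. Choose symmetric $b_R\in C_c(F_R)$ with $0\le b_R\le1$ and $b_R\to\mathbf 1_{\{x_ny_n<0\}}$ a.e.\ as $R\to\infty$. Any sequence of coefficients that agree with $1+\delta b_R$ on $F_R$ converges a.e.\ to $A^*$. By (F5) we can fix $R=R_\delta$ and $b=b_R$ so that $\Phi^{e_n}(0,r)<\delta r^s$ for every coefficient equal to $1+\delta b$ on $F_R$.

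\emph{Step 3: layers.} Given a unit vector $\nu_0$, a rotation $O$ with $O\nu_0=e_n$, and $\ell\in(0,1/4]$, define the layer
\[
a(x,y)=\delta\sum_{\xi\in2R\ell\mathbb Z^n}b\Big(\frac{O(x-\xi)}\ell,\frac{O(y-\xi)}\ell\Big).
\]
It is uniformly continuous, $0\le a\le\delta$, and it is supported in the band $\ell/R<|x-y|<2R\ell$. Suppose that $A=1+a$ in this band. Step 2 and scaling give $\Phi_\ell^{\nu_0}(\xi,r\ell)\le\delta r^s\ell^{2s}$ at each lattice point $\xi$. We apply the rescaled form of \eqref{eq.shift}, then \eqref{eq.cocycle} and \eqref{eq.measure}, to get
\begin{equation}\label{eq.drop}
\Theta_\nu(z,r\ell)\le c\,\delta\,\Theta_\nu(z,\ell)\qquad\text{if }|\nu-\nu_0|\le r\text{ and }z\in Z_\ell:=2R\ell\mathbb Z^n+B_{r\ell} .
\end{equation}
The set $Z_\ell$ has a positive density that depends on $\delta$ but not on $\ell$. As $\ell\to0$, it covers this proportion of any given bounded measurable set, in the limit.

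\emph{Step 4: the coefficient.} For $m=1,2,\dots$ we take $\delta=2^{-m}$ and a finite $r_\delta$-net of directions $\nu_0$. For each $\nu_0$ in the net we choose finitely many layers, one after another, so that their sets $Z_\ell$ cover $B_m$ up to measure $2^{-m}$. At each choice we take $\ell$ so small that the new band lies below all previous bands. Let $A$ be $1$ plus the sum of all the layers. The bands are disjoint and the amplitudes tend to zero. So $1\le A\le2$, and $A$ is uniformly continuous.

Fix $\nu$. By the Borel--Cantelli lemma, for a.e.\ $z$ the inequality in \eqref{eq.drop} holds along a sequence with $\delta\to0$ and $\ell\to0$. At such a point, $\Theta_\nu(z,\rho)$ cannot have a finite positive limit as $\rho\to0$. But for a.e.\ $z$ its square converges to $|B_1|$ times the density of the absolutely continuous part of $\mu_\nu$. Hence $\mu_\nu$ is singular, and $\Theta_\nu(z,\rho)\to0$ for a.e.\ $z$.

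By \eqref{eq.sup}, $Q_r\to0$ a.e. By Theorem \ref{thm.mean}, $\int_{B_1}Q_r^2\,dh\asymp1$ for small $r$. Vitali's theorem gives the claim for $q<2$. If $Q_r$ were bounded in $L^q(B_1)$ along a sequence $r\to0$ for some $q>2$, the same theorem would give $\int_{B_1}Q_r^2\,dh\to0$ along it, a contradiction.
\end{proof}

\end{document}
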